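\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\err}{\mathfrak e}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ru}{R^{\uparrow}}
\newcommand{\Rr}{R^{\rightarrow}}

\begin{document}
\title[The Correlation Length of Finite-Range Ising Models]{Universality of the Correlation Length Exponent in Two-Dimensional Finite-Range Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
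We prove that every Ising ferromagnet on $\Z^2$ with a finite-range, square-symmetric pair interaction has Onsager's exponent $\nu=1$: its mass is asymptotic to $A(\beta_c-\beta)$ as $\beta\uparrow\beta_c$, with $0<A<\infty$. Its characteristic length has order $|\beta-\beta_c|^{-1}$ on both sides of the transition, and its specific heat has no power-law divergence. The interaction need not be planar, reflection positive, or close to a solvable one.

In place of fermionic observables, we compare the model on a torus with the model on a double cover. Two product formulae, which for planar graphs come from Pfaffians, are shown to hold up to the probability that two random current clusters cross without meeting. Iterating them gives a renormalisation flow whose expanding eigenvalue can be computed.
\end{abstract}
\maketitle

\section{Introduction}

Above its critical temperature, the correlations of the Ising model decay exponentially, at a rate $m(\beta)$ called the \emph{mass}. For nearest-neighbour interactions on the square lattice, Onsager's solution \cite{Ons} shows that the mass vanishes linearly at $\beta_c$. The correlation length exponent is thus $\nu=1$, and this is why the \emph{massive} regime on a lattice of mesh $\delta$ lies at distance of order $\delta$ from criticality. Universality predicts the same exponent for every finite-range ferromagnet in two dimensions.

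On planar graphs the massive regime is well understood, thanks to fermionic observables. The order of the \emph{characteristic length}, the scale at which crossing probabilities leave their critical values, was found on the square lattice in \cite{DGP,DM}. Park \cite{Park} obtained it on isoradial lattices, together with convergence of the massive observables and massive Russo-Seymour-Welsh (RSW) estimates. Later work treats spin correlations \cite{CIM} and interfaces \cite{OAI1}. The exact relations behind these results are lost once edges may cross.

Beyond planarity there have been two kinds of results. For \emph{sufficiently small} perturbations of the nearest-neighbour model, the renormalisation group gives the thermal exponents \cite{PS,GGM}, and conformal limits of correlations have recently been obtained \cite{OAI2}. For interactions of \emph{arbitrary strength}, Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW} proved that critical boundary correlations are asymptotically Pfaffian. This \emph{emergent planarity} does not by itself determine an exponent. Under the hypotheses of \cite{ADTW} we prove that $\nu=1$. To our knowledge this was open already for next-nearest-neighbour couplings that are not small.

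Our starting point is that a loop configuration on a double cover of a torus projects to a pair of configurations on the base. For a graph embedded in the torus, this gives the product formula for Kasteleyn's Pfaffians (cf.\ \cite{KOS}). In general the formula has an error term, which we control with the main idea of \cite{ADTW}: loops of an independent current join two paths near a point where they cross. Partition functions on double covers were compared in \cite{Ruo}, and a current expansion on two-sheeted covers is used in \cite{Wat} to study Lee-Yang zeros. Other borrowed arguments are credited where they appear.

\subsection{Discrete Setting}

\subsubsection*{The Model}
Fix $J:\Z^2\setminus\{0\}\to[0,\infty)$, invariant under the symmetries of the square, whose support is finite and generates $\Z^2$. Let $r_0$ be its range. The pair $\{x,y\}$ is an edge if $J_{y-x}>0$, and it carries the coupling $\beta J_{y-x}$. There is no magnetic field. We identify $\Z^2$ with $\Z[i]$, write $|\cdot|$ for the sup norm and $B_n(z)$ for its balls, and set $B_n=B_n(0)$.

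On a weighted graph $H$ put $G_H(x,y)=\av{\sigma_x\sigma_y}_H$. Boundary conditions are free unless stated. The mass is
\[
m=m(\beta)=\lim_{n\to\infty}-\tfrac1n\log G_{\Z^2}(0,n).
\]
By Griffiths' inequalities and symmetry, $G_{\Z^2}(0,x)\le e^{-m|x|}$ and $m$ is upper semicontinuous. Sharpness \cite{ABF,DT} says that $\av{\sigma_0}^+_{B_n}$ decays exponentially for $\beta<\beta_c$, and that $m(\beta_c)=0$. So $m(\beta)\to0$ as $\beta\uparrow\beta_c$.

\subsubsection*{Tori}
Let $T=\Z^2/\Lambda$. The high-temperature expansion defines a random even subgraph $\eta$ of $T$, with weight $\prod_{e\in\eta}\tanh(\beta J_e)$. It has a homology class $[\eta]\in\Lambda/2\Lambda$, and we put $w_h=\PP[[\eta]=h]$. In terms of spins, $w_0$ is the mean of the four partition functions with periodic or antiperiodic boundary conditions, divided by the periodic one. We write $T(L,M)=\Z^2/(L\Z+iM\Z)$ and $T_L=T(L,L)$. \textbf{In this notation $L$, $M$ and $K=M/L\ge1$ are powers of $2$.}

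\subsubsection*{Conventions}
Throughout, $\beta\in[\beta_c/2,2\beta_c]$. Constants $c,C>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $J$ unless indicated. Scales are assumed to exceed a large constant, and we ignore rounding.

\subsection{Statement of the Theorems}

\begin{thm}\label{thm:mass}
There is $A=A(J)\in(0,\infty)$ such that
\[
m(\beta)=(A+o(1))(\beta_c-\beta)\qquad\text{as }\beta\uparrow\beta_c.
\]
\end{thm}
\begin{proof}
The slope is constructed on tori in Corollary \ref{cor:slope}, and Proposition \ref{prop:nondeg} shows that it is not zero. Proposition \ref{prop:mass} identifies it with the slope of $m$.
\end{proof}

The next theorem gives the characteristic length on both sides of $\beta_c$, as \cite{Park} does for isoradial lattices. Here $w_0$ plays the role of a crossing probability. Its critical value $1/2$ is exact for the nearest-neighbour model, where it expresses self-duality.

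\begin{thm}\label{thm:window}
On $T_L$ at $\beta_c$ we have $w_0=\frac12+O(L^{-c})$ and $-\partial_\beta w_0\asymp L$. For small $\epsilon>0$ and large $L_*=L_*(\epsilon)$, let $L(\beta)$ be the least $L\ge L_*$ with $|w_0(T_L,\beta)-\frac12|\ge\epsilon$. Then for $\beta\ne\beta_c$ close to $\beta_c$,
\[
c(\epsilon)\le|\beta-\beta_c|\,L(\beta)\le C(\epsilon).
\]
\end{thm}
\begin{proof}
The statements at $\beta_c$ are contained in Corollaries \ref{cor:mult} and \ref{cor:slope} and Proposition \ref{prop:nondeg}. The last one is proved in Section \ref{sub:char}.
\end{proof}

Finally, the specific heat exponent satisfies $\alpha\le0$ in the following sense.

\begin{thm}\label{thm:heat}
Let $f(\beta)$ be the pressure. For every $\gamma>0$ and small $\delta>0$,
\[
f(\beta_c+\delta)+f(\beta_c-\delta)-2f(\beta_c)\le C(\gamma)\,\delta^{2-\gamma},
\]
and the specific heat per site of $T_L$ at $\beta_c$ is at most $C(\gamma)L^\gamma$.
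\end{thm}
\begin{proof}
By Proposition \ref{prop:noise} and Corollary \ref{cor:rsw}(c), the centred energy of $T_L$ at $\beta_c$ has bounded exponential moments on the scale $L^{1+\gamma}$. This gives the second claim. It also shows that the pressure $f_L$ of $T_L$ has second difference $O(L^{-2})$ at step $c(\gamma)L^{-1-\gamma}$. By Lemma \ref{lem:lift} and Proposition \ref{prop:flow}, $f\le f_L$ for all $\beta$, and $f(\beta_c)\ge f_L(\beta_c)-CL^{-2}$. As $\gamma$ is arbitrary, the first claim follows.
\end{proof}

We do not identify a scaling limit, nor the logarithm expected in the specific heat.

\subsection{Structure of the Paper}
Section \ref{sec:cur} constructs macroscopic cycles and shows that crossing paths are joined with probability tending to one. Section \ref{sec:cov} proves the covering identities and runs the flow with errors $o(1)$, which yields a power-law bound on the susceptibility. Section \ref{sec:quant} uses that bound to make the errors polynomially small, and shows that the flow expands by the factor $2$ when lengths double. Section \ref{sec:th} differentiates the flow in the temperature, and Section \ref{sec:mass} passes from tori to the plane. The Appendix proves a moment bound.

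\section{Currents and Crossing Estimates}\label{sec:cur}

\subsection{Graphical Representations}
Let $H$ be a finite graph with couplings $\beta_e\ge0$, and let $t_e=\tanh\beta_e$. The \emph{sources} of a subgraph are its vertices of odd degree. Give each subgraph $\eta$ with source set $X$ the weight $\prod_{e\in\eta}t_e$. Call the total weight $Z[X]$, and put $Z=Z[\emptyset]$, so that $\av{\sigma_X}=Z[X]/Z$. The (trace of the) \emph{current} with sources $X$ is obtained from $\eta$ by \emph{sprinkling}: each other edge is added independently with probability $1-1/\cosh\beta_e$.

We write $\phi$ for the FK-Ising measure and $\phi^1$ for its wired version. We freely use the FKG inequality, finite energy and comparison of boundary conditions \cite{Gri}, and Griffiths' inequalities. We also need the following facts; see \cite{ADTW,ADS,GJ,Lis} for the first three.

\begin{enumerate}
\item[(F1)] Without sources, $\eta$ is a uniform even subgraph of a sample $\omega$ of $\phi$. With sources $x,y$, it is a uniform subgraph with these sources of a sample of $\phi[\,\cdot\mid x\lr y]$.
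\item[(F2)] (Switching.) Let $H'$ be a subgraph of $H$. For independent currents $\n_1$ on $H$ and $\n_2$ on $H'$, with sources $X$ and $X'$,
\[
\av{\sigma_X}_H\av{\sigma_{X'}}_{H'}\,\PP[x\lr y\text{ in }(\n_1\cup\n_2)\cap H']\le\av{\sigma_X\sigma_x\sigma_y}_H\av{\sigma_{X'}\sigma_x\sigma_y}_{H'}.
\]
\item[(F3)] For independent currents on the same graph put $\n=\n_1\cup\n_2$ and $\zeta=\eta_1\triangle\eta_2$. The weight of $(\eta_1,\eta_2,\n)$ is
\begin{equation}\label{eq:weight}
\prod_{e\in\zeta}t_e\prod_{e\in\n\setminus\zeta}t_e^2\prod_{e\notin\n}(1-t_e^2).
\end{equation}
So, given $(\n,\zeta)$, the graph $\eta_1$ is uniform among the subgraphs of $\n$ with its sources. Once some clusters of $\n$ (or of $\eta$) containing all the sources have been explored, the rest is the sourceless model on the remaining graph.
\item[(F4)] (\cite{New}.) The sum $\Phi_U=\sum_{x\in U}\sigma_x$ satisfies $\av{\Phi_U^{2k}}\le(2k-1)!!\,\av{\Phi_U^2}^k$.
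\item[(F5)] (\cite{AD}; see the Appendix.) Let $\PP^{xy}$ be the law in (F3) when one current has sources $x,y$ and the other has none. If $\mathcal C$ is the cluster of $x$ in $\n$, then, with matrix powers,
\[
G(x,y)\,\EE^{xy}|\mathcal C|=G^2(x,y),\qquad G(x,y)\,\EE^{xy}|\mathcal C|^2\le2G^3(x,y).
\]
\end{enumerate}

A \emph{parity} $\theta$ assigns to a cycle its winding number mod $2$ around a point or, on a torus, a linear function of its class in $\Lambda/2\Lambda$. By (F1) and (F3),
\begin{equation}\label{eq:mu}
\mu_\theta:=\EE(-1)^{\theta(\eta)}=\phi[\text{no $\theta$-odd cycle}]=\PP[\n\text{ has no $\theta$-odd cycle}].
\end{equation}
In particular $\mu_\theta$ decreases with the couplings.

Edges are drawn as segments. Two paths \emph{cross} if they intersect as curves, and \emph{touch} if they come within distance $1$. Near each place where they touch, sprinkling joins them with probability at least $c$.

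\begin{lem}\label{lem:area}
Let two paths $P,Q$ have displacements $d,d'$. There are at least $|d||d'|$ pairs $(v,j)\in\Z^2\times\{0,1\}$ such that $P$ touches $i^jQ+v$.
\end{lem}
\begin{proof}
Suppose $d\wedge d'\ne0$. Modulo $\Z d+\Z d'$, the curves $P$ and $Q+v$ are closed and have independent homology, so they meet for every $v\in\mathbb R^2$. Hence $P-Q$ has area at least $|d\wedge d'|$, and at least that many lattice points lie within distance $1$ of it. Finally, $|d\wedge d'|+|d\wedge id'|\ge|d||d'|$.
\end{proof}

\subsection{Bounds on the Susceptibility}
In this subsection and the next, $\beta\le\beta_c$ and $n\le1/m(\beta)$. Put $g_n(w)=G_{B_n}(0,w)$ and $\chi_n=\sum_wg_n(w)$. The first lemma is a scale-invariant form of the Simon-Lieb criterion \cite{Sim,Lieb}.

\begin{lem}\label{lem:spread}
We have $\chi_n^{\mathrm{far}}:=\sum_{|w|\ge n/16}g_n(w)\gtrsim\chi_{n/40}+n$.
\end{lem}
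\begin{proof}
Let $R=n/8$, $0<|w|\le R/5$ and $|y|>10R$. Let $\n_1$ have sources $0,y$ in a large box $H$. A path of $\eta_1$ from $0$ to $y$, stopped on leaving $B_{2R}$, ends with a crossing $P$ of $B_{2R}\setminus B_R$. Let $\n_2$ be a current on $H'=B_{5R}(v)$ with sources $v,v+i^jw$, obtained by rotating and translating a single sample. Stop its path from $v$ at distance $|w|$.

By Lemma \ref{lem:area}, this path touches $P$ for at least $cR|w|$ pairs $(v,j)$. All these pairs have $|v|\le3R$ and $|v+i^jw|\ge R/2$. For each of them, sprinkling connects $0$ to $v$ in $H'$ with probability at least $c$. Summing (F2) over $(v,j)$ and letting $H\uparrow\Z^2$ gives
\[
cR|w|\,g_{5R}(w)\,G_{\Z^2}(0,y)\le2\chi_n^{\mathrm{far}}\max_{|v|\le3R}G_{\Z^2}(v,y).
\]
If $2\chi^{\mathrm{far}}_n\le e^{-4}cR|w|g_{5R}(w)$, iteration would give $m\ge4/(3R)$, which is excluded. Hence $g_{5R}(w)\lesssim\chi_n^{\mathrm{far}}/(R|w|)$. Take $|w|=1$ for one bound and sum over $w$ for the other.
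\end{proof}

\begin{lem}\label{lem:hyper}
Let $H$ be a finite ferromagnet containing $B_{13n}$ as a subgraph, with no other edge meeting $B_{3n}$. Then $\av{\Phi_{B_n}^2}_H\lesssim n^2\chi_{17n}^2/\chi_{n/40}$.
\end{lem}
\begin{proof}
Let $k$ be a large constant and $x_1,\dots,x_{2k}\in B_n$. Let $\n_1$ be a current on $H$ with these sources, counted mod $2$. For $v\in B_{3n}$, $j\in\{0,1\}$ and $n/16\le|w|\le n$, let $\n_2$ be a current on $H'=B_{10n}(v)$ with sources $v,v+i^jw$. Let $F$ be the event that $x_l\lr x_{l'}$ within $H'$ for some $l\ne l'$. We claim that $\sum_{v,j}\PP[F]\gtrsim n^2$.

Given $\eta_1$, the event $F$ is certain unless every $x_l$ starts a path of $\eta_1$ leaving $B_{2n}$. Stop these paths on exit, and stop the path of $\n_2$ at distance $n/16$ from $v$. Each of the $2k$ paths touches the latter for at least $n^2/16$ pairs $(v,j)$, out of $Cn^2$ pairs in total. For $k$ large, at least $n^2/32$ pairs therefore give contact with two of the paths. Sprinkling proves the claim.

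Apply (F2) to each pair $x_l,x_{l'}$, and sum over all the variables. With $\Phi=\Phi_{B_n}$, and using (F4),
\[
n^2\chi_n^{\mathrm{far}}\av{\Phi^{2k}}_H\lesssim\av{\Phi^{2k-2}}_H\av{\Phi_{B_{4n}}^4}_{B_{13n}}\lesssim\av{\Phi^{2k-2}}_H(n^2\chi_{17n})^2.
\]
Since $\av{\Phi^{2k}}\ge\av{\Phi^{2k-2}}\av{\Phi^2}$, Lemma \ref{lem:spread} concludes.
\end{proof}

\subsection{Open Cycles}

\begin{lem}\label{lem:tube}
Let $H$ contain the $6n$-neighbourhood of a segment $[z,z']$ of length at most $\kappa n$. Suppose that the row sums of $G_H$ are at most $D\chi_{n/40}$. Then the sum of $G_H$ over $B_{2n}(z)\times B_{2n}(z')$ is at least $c(\kappa,D)n^2\chi_{n/40}$.
\end{lem}
\begin{proof}
The matrix $\hat G=G_H/(D\chi_{n/40})$ has norm at most $1$. For $x$ within $5n$ of the segment, $G_H(x,x+w)\ge g_n(w)$. By Lemma \ref{lem:spread} and symmetry, the steps with $|w|\ge n/16$ within angle $\pi/4$ of any given direction have $g_n$-mass $\gtrsim\chi_{n/40}$. Such a step, aimed at a point at Euclidean distance at least $2n$, reduces the squared distance by $cn^2$. Aim successively at points spaced $n$ apart on the segment. This gives $1\le k\le C(\kappa)$ with $(f,\hat G^kf')\ge c(\kappa,D)$, where $f,f'$ are the $\ell^2$-normalised indicators of the two boxes.

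By (F5) and Cauchy-Schwarz, nonnegative vectors $f_1,f_2$ of norm at most $1$ satisfy
\[
(f_1,\hat G^2f_2)^2\le2(f_1,\hat Gf_2)(f_1,\hat G^3f_2)\le2(f_1,\hat Gf_2).
\]
Taking $f_1=\hat G^{k-2}f$ and $f_2=f'$ lowers $k$ by one. Repeat until $k=1$.
\end{proof}

Let $\Gamma$ be a closed polygon, in the plane or in a torus, with at most $\kappa$ sides. The sides are alternately horizontal and vertical, with lengths in $[0,\kappa n]$. Let $\theta$ be a parity with $\theta(\Gamma)=1$. On a torus, assume that the $50n$-neighbourhood of each side is embedded. In the plane, assume that it avoids the point defining $\theta$.

\begin{prop}\label{prop:ring}
Suppose $\chi_{(\kappa+50)n}\le D\chi_{n/40}$. Under the free measure $\phi$ on the $20n$-neighbourhood of $\Gamma$, there is a $\theta$-odd open cycle with probability at least $c(\kappa,D)$.
\end{prop}
\begin{proof}
Let $R_1,\dots,R_k$ be the rectangles of half-width $6n$ around the sides, prolonged by $16n$ at both ends. Let $x_j,y_j$ range over the two boxes of radius $2n$ centred $10n$ beyond the ends of side $j$, and let $U$ be the union of these boxes. Let $F_{\mathbf x}$ be the event that $x_j\lr y_j$ in $R_j$ for every $j$. By FKG and Lemma \ref{lem:tube},
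\begin{equation}\label{eq:first}
\sum_{\mathbf x}\phi[F_{\mathbf x}]\ge c(\kappa,D)(n^2\chi_{n/40})^k.
\end{equation}

We glue along minimal paths, in the spirit of \cite{DST}. On $F_{\mathbf x}$, let $\gamma_j$ be the first open self-avoiding path from $x_j$ to $y_j$ in $R_j$, for a fixed order. Consecutive paths cross near a corner of $\Gamma$. At one such crossing for each corner, choose a lattice path of bounded length joining them, as a function of the $\gamma_j$. Together with pieces of the $\gamma_j$, these short paths form a $\theta$-odd closed walk.

Go through the edges of the short paths in turn. Open an edge unless the endpoints of its lift are already connected in the double cover defined by $\theta$. In the end some vertex of the cover is connected to its twin, so there is an odd cycle. An edge of $R_j$ opened in this way joins distinct clusters of $R_j$, so every $\gamma_j$ is unchanged. The modified places can thus be read from the new configuration. By finite energy, $\phi[F_{\mathbf x},\text{ odd cycle}]\ge c(\kappa)\phi[F_{\mathbf x}]$.

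Finally $\sum_{\mathbf x}\mathbf 1_{F_{\mathbf x}}\le Y^k$, where $Y=\sum_{x,y\in U}\mathbf 1_{x\lr y}=\EE[\Phi_U^2\mid\omega]$. By (F4) and Lemma \ref{lem:hyper}, $\phi[Y^{2k}]\le C(\kappa,D)(n^2\chi_{n/40})^{2k}$. Cauchy-Schwarz and \eqref{eq:first} conclude.
\end{proof}

\subsection{Joining Two Paths}
Let $T$ be a torus whose shortest period has length $L$. Consider two paths started in $B_{2r_0}(z)$ and stopped on leaving $B_{L/4}(z)$. Let $\varepsilon(T)$ be the supremum, over $z$ and such paths, of the probability that a sourceless current does not join them inside $B_{L/4}(z)$. The following is a version of the key step of \cite{ADTW}.

\begin{prop}\label{prop:glue}
We have $\varepsilon(T)\to0$ as $L\to\infty$ and $\beta\to\beta_c$.
\end{prop}
\begin{proof}
Take a subsequential local limit, around $z$, of $\omega$, $\eta$, the current and the two paths. The paths become infinite self-avoiding paths $\gamma,\gamma'$, and it suffices to show that they are almost surely joined. The limiting current is stationary and insertion tolerant, so it has at most one infinite cluster (Burton-Keane, \cite[Theorem 7.9]{LP}).

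Shift $\gamma$ by a small generic vector, and let $\theta$ be the parity around its starting point. As $\chi_n\le(2n+1)^2$, the hypothesis of Proposition \ref{prop:ring} holds at $\beta_c$ for infinitely many $n$ if $D$ is large. So $\omega$ almost surely has $\theta$-odd cycles outside every box.

Let $F$ be the event that only finitely many finite components of $\eta$ are $\theta$-odd, and that the infinite components cross $\gamma$ only finitely often. On $F$ let $X$ be $-1$ to the sum of these two numbers, and let $X=0$ otherwise. Add to $\eta$, mod $2$, an odd cycle of $\omega$ outside $B_n(z)$, chosen as a function of $\omega$. By (F1) this preserves the law. It reverses the sign of $X$ and changes nothing in $B_n(z)$. So $X$ is orthogonal to all local functions, and $F$ is null. The same holds for $\gamma'$.

Hence either infinitely many components of $\eta$ cross both paths, or each path is crossed infinitely often by infinite components. In the first case sprinkling joins the paths. In the second it joins both to the unique infinite cluster.
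\end{proof}

\section{Double Covers of the Torus}\label{sec:cov}

\subsection{The Covering Identities}
On $T=\Z^2/\Lambda$ define
\[
q_0=2w_0-1,\qquad q_h=1-2w_h\quad(h\ne0),\qquad\pi=\phi[\text{all open cycles have class }0].
\]
For an embedded graph, the $Zq_h$ are the four Pfaffians. The \emph{rank} of a subgraph is the dimension of the span of its cycle classes in $\Lambda/2\Lambda$. Let $\theta$ range over the three nonzero parities. By (F1), \eqref{eq:mu} and FKG, for $h\neq0$ and $\theta\ne\theta'$,
\begin{equation}\label{eq:q}
q_0=\pi-\tfrac12\phi[\text{rank }2]=\tfrac12\Big(\sum_\theta\mu_\theta-1\Big),\qquad q_h\ge\pi\ge\mu_\theta\mu_{\theta'}.
\end{equation}
The $w_h$ are linear in the monotone quantities $\mu_\theta$. So when couplings increase,
\begin{equation}\label{eq:mono}
|\Delta w_h|\lesssim|\Delta q_0|.
\end{equation}
Let $h,h',h''$ be the nonzero classes and let $\theta(h)=0$. Computing $\EE[(-1)^{\theta(\eta_1)};[\zeta]=h]$ by (F3) gives
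\begin{equation}\label{eq:rank1}
\PP[\n\text{ has rank }1,\ [\zeta]=h]=2(w_0w_h-w_{h'}w_{h''}).
\end{equation}

Let $a,b$ be a basis of $\Lambda$, with coordinates $\theta_a,\theta_b$ mod $2$. Let $T'$ be the double cover with periods $2a,b$. Primes refer to $T'$, and $\rho=Z'/Z^2$. Let $N$ be the number of sourceless clusters $\mathcal C$ of $\n$ with $\theta_a(\zeta\cap\mathcal C)=1$. If $\n$ has no $\theta_a$-odd cycle, then half the $a$-coordinate, mod $2$, defines a further parity $\theta_{2a}$ on its even subgraphs.

\begin{lem}\label{lem:lift}
We have $\rho=\PP[N=0]\in[\mu_{\theta_a},1]$, and
\begin{equation}\label{eq:Glift}
\mu_{\theta_a}G_T(x,y)\le G_{T'}(x,y)+G_{T'}(x,y+a)\le\rho^{-1}G_T(x,y).
\end{equation}
The class of $\eta'$ can be sampled from $(\n,\zeta)$ conditioned on $N=0$, as follows. Its $b$-coordinate is $\theta_b(\zeta)$. Its $2a$-coordinate is uniform if $\n$ has a $\theta_a$-odd cycle, and equals $\theta_{2a}(\zeta)$ otherwise.
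\end{lem}
\begin{proof}
Given $\eta'$, let $\zeta$ be the set of edges of $T$ with exactly one lift in $\eta'$. Let $\n$ consist of the edges with at least one lift in $\eta'$, and of each other edge with probability $t_e^2$. The weight of $(\eta',\n)$ is again \eqref{eq:weight}. Two even graphs $\eta'$ compatible with the same $(\n,\zeta)$ differ by the full preimage of an even subgraph of $\n$. So, if there are any, there are as many of them as pairs $(\eta_1,\eta_2)$.

To decide existence, lift each edge of $\zeta$ arbitrarily. The sources of the result form the preimage of a set $X$, and $|X\cap\mathcal C|\equiv\theta_a(\zeta\cap\mathcal C)$ for each cluster $\mathcal C$. A subgraph of $\n$ with sources $X$ therefore exists exactly when $N=0$. This proves $\rho=\PP[N=0]$.

With sources $x,y$, the condition on their cluster holds for exactly one lift of $y$. So the middle term of \eqref{eq:Glift} equals $\rho^{-1}G_T(x,y)\PP^{xy}[N=0]$. This probability is at least $\mu_{\theta_a}$, by (F3) and \eqref{eq:mu}.

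Finally, the preimage of a cycle $\gamma$ has class $\theta_a(\gamma)\cdot2a$. If $\n$ has no $\theta_a$-odd cycle, it lifts to two disjoint copies, and one choice of $\eta'$ is a copy of $\zeta$.
\end{proof}

Let $\cE$ be the event that two distinct clusters of $\n$ contain cycles with linearly independent classes. Define
\[
E_1=\{[\zeta]=b,\ N>0\}\subset\cE,\qquad E_2=\{\n\text{ has no $\theta_a$-odd cycle},\ \theta_b(\zeta)=0,\ \theta_{2a}(\zeta)=1\},
\]
and put $\err=\varepsilon(T)/\pi(T)^2$.

\begin{prop}\label{prop:cover}
We have
\begin{align}
\rho\,q_0'&=q_0q_b+\PP[E_1]-2\PP[E_2],\label{eq:id0}\\
\rho\,q_{2a}'&=q_aq_{a+b}-\PP[E_1]-2\PP[E_2].\label{eq:id1}
\end{align}
Moreover $\PP[\cE]+\PP[E_2]\lesssim\err$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:lift} and (F3),
\begin{align}
\rho(w'_b+w'_{2a+b})&=\PP[[\zeta]=b]-\PP[E_1]=2(w_0w_b+w_aw_{a+b})-\PP[E_1],\label{eq:sig}\\
\rho(w'_0-w'_{2a})&=\EE[(-1)^{\theta_a(\eta_1)};[\zeta]=0]-2\PP[E_2]=w_0^2+w_b^2-w_a^2-w_{a+b}^2-2\PP[E_2].\label{eq:dis}
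\end{align}
Their difference and their sum are \eqref{eq:id0} and \eqref{eq:id1}.

\emph{The event $\cE$.} Call a component of $\eta_1$ \emph{winding} if it has positive rank. Explore the components one at a time. Whatever has been found, a further winding component exists with probability at most $1-\pi$. So the expected number of pairs of winding components is $O(\pi^{-2})$. The current $\n_2$ is independent of $\eta_1$, and it fails to join a given pair that crosses with probability at most $\varepsilon$. On the other hand, given $(\n,\zeta)\in\cE$, with probability at least $1/16$ the restrictions of $\eta_1$ to the two clusters have independent classes. They then contain winding components that cross and are not joined.

\emph{The event $E_2$.} Given $(\n,\zeta)\in E_2$, with probability at least $1/4$ we have $\theta_b(\eta_1)=0$ and $\theta_{2a}(\eta_1)=1$. Decompose such an $\eta_1$ into cycles. Each has two lifts to $T'$.

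If two of the cycles have non-parallel homology in $\Lambda$, then a lift of one crosses both lifts of the other. Otherwise all homologies are multiples of a primitive vector $v$. The two parity conditions force $\theta_a(v)=1$, and some cycle has homology $kv\ne0$. A lift of that cycle to the plane meets its translate by $v$, because both run along the same minimal strip and reach both of its sides. So the two lifts of this cycle to $T'$ cross.

In either case, joining paths locally at one or two points determined by $\eta_1$ creates a $\theta_a$-odd cycle. The current $\n_2$ fails to do so with probability at most $2\varepsilon$.
\end{proof}

\subsection{The Flow on Square Tori}
Let $S_j=\Z^2/(1+i)^j\Z^2$, a square torus of side $L_j=2^{j/2}$. With $a=(1+i)^j$ and $b=d:=a+ia$, its double cover is $S_{j+1}$, whose diagonal class is $2a$. By symmetry $w_a=w_{a+d}$. On $S_j$ define
\[
s_j=q_0/q_a,\qquad t_j=q_d/q_a,\qquad R_j=q_d/\rho .
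\]
Since the $w_h$ sum to $1$,
\begin{equation}\label{eq:st}
\frac1{q_a}=1+\frac{t-s}2,\qquad\frac{2w_a}{q_a}=\frac{t-s}2,\qquad\frac{2w_0}{q_a}=1+\frac{t+s}2,\qquad\frac{2w_d}{q_a}=1-\frac{t+s}2.
\end{equation}
Two of the $\mu_\theta$ equal $w_0-w_d=q_a(s+t)/2$. By \eqref{eq:rank1}, $w_0w_d\ge w_a^2$. Therefore
\begin{equation}\label{eq:disc}
|s|\le t,\qquad s^2+t^2\le2,\qquad\pi\gtrsim(s+t)^2.
\end{equation}

\begin{prop}\label{prop:flow}
At $\beta_c$ we have $s_j\to0$ and $t_j\in[1-o(1),\sqrt2]$. Hence $\pi(S_j)\ge c$ and $\rho(S_j)\ge c$ for all large $j$ and all $\beta\le\beta_c$.
\end{prop}
\begin{proof}
Suppose $s_j+t_j\ge1/10$, so that $\err\lesssim\varepsilon$, and suppose that $\varepsilon$ is small. Proposition \ref{prop:cover} gives $\rho q_0'=q_a^2st+O(\varepsilon)$ and $\rho q_d'=q_a^2+O(\varepsilon)$. Also
\[
2\rho\le2\PP[N\text{ even}]=1+(1-4w_a)^2=q_a^2\big(2+\tfrac12(t-s)^2\big).
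\]
As $2q_a'=2-q_d'+q_0'$, we get $4\rho q_a'\le q_a^2(2+s^2+t^2)+O(\varepsilon)$. Thus
\begin{equation}\label{eq:flow}
s_{j+1}=s_jt_jt_{j+1}+O(\varepsilon),\qquad t_{j+1}\ge\frac4{2+s_j^2+t_j^2}-O(\varepsilon).
\end{equation}
By \eqref{eq:disc}, this implies $t_{j+1}\ge1-O(\varepsilon)$, and also $s_j^2+t_j^2\ge0.8$ because $t_{j+1}\le\sqrt2$. When $t_j\ge1-O(\varepsilon)$, it implies
\begin{equation}\label{eq:expand}
t_jt_{j+1}\ge\frac4{3+s_j^2}-O(\varepsilon).
\end{equation}

We now use continuity in $\beta$ to stay where \eqref{eq:flow} is valid. For fixed $\beta<\beta_c$, sharpness gives $(s_j,t_j)\to(1,1)$. Fix a small $\varepsilon_0$. By Proposition \ref{prop:glue}, choose $\beta_1<\beta_c$ and $j_0$ with $\varepsilon(S_j)\le\varepsilon_0$ for $\beta\in[\beta_1,\beta_c]$ and $j\ge j_0$. Let $\mathcal B$ be the closed set of $\beta\in[\beta_1,\beta_c]$ such that $s_j\ge-1/2$ and $s_j+t_j\ge1/10$ for all $j\ge j_0$. Increasing $j_0$, we may assume $\beta_1\in\mathcal B$.

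For $\beta\in\mathcal B$ we must have $s_j\ge-C\varepsilon_0$ for all $j\ge j_0$. Otherwise \eqref{eq:flow} and \eqref{eq:expand} would drive $s_j$ below $-1/2$. So the inequalities defining $\mathcal B$ are strict. If moreover $\beta<\beta_c$, the orbit enters the interior of the region $\{s\ge1/2,\ t\ge1-C\varepsilon_0\}$, which is forward invariant. Thus $\mathcal B$ is relatively open in $[\beta_1,\beta_c)$, and it follows that $\beta_c\in\mathcal B$.

At $\beta_c$ the errors tend to zero, so \eqref{eq:expand} leaves only $s_j\to0$ or $s_j\to1$. Let $\chi(T)=\sum_yG_T(0,y)$. By \eqref{eq:Glift},
\begin{equation}\label{eq:chilift}
\chi(S_{j+1})\le\chi(S_j)/\rho(S_j).
\end{equation}
If $s_j\to1$, then $\rho\ge1-4w_a\to1$ and $\chi(S_j)=L_j^{o(1)}$. This contradicts Lemma \ref{lem:spread}. The last assertion follows from \eqref{eq:disc}, monotonicity of $\pi$, and $\rho\ge\pi$.
\end{proof}

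\begin{cor}\label{cor:doubling}
For $\beta\le\beta_c$ and $L\le1/m$ we have $\chi_{KL}\le\chi(T_{4KL})\le C(K)\chi_L$. So the hypothesis of Proposition \ref{prop:ring} holds with $D=D(\kappa)$ for all $n\le1/m$, and the bound in Lemma \ref{lem:hyper} is $O(n^2\chi_n)$.
\end{cor}
\begin{proof}
By \eqref{eq:chilift}, $\chi(T_{2L})\lesssim\chi(T_L)$. It remains to bound $F(L)=\chi(T_{4L})/\chi_L$. Cover $T_L$ by boxes of radius $L/32$. Lemma \ref{lem:hyper} gives $\chi(T_L)\lesssim\chi_L^2/\chi_{L/2048}$. Together these bounds give $F(L)^2\lesssim F(L/2048)$, so $F$ is bounded.
\end{proof}

\subsection{Rectangular Tori}
The expansion rate of \eqref{eq:flow} is easiest to read on long tori. On $T(L,M)$ take $a=L$ and $b=iM$, and set
\[
p=w_b+w_{a+b},\qquad\mu=w_0-w_a,\qquad y=\frac{q_0}{q_a}=\frac{\mu-p}{\mu+p}.
\]
Here $2p=\phi[\text{there is a $\theta_b$-odd cycle}]$, and $\mu$ is the mean of the two $\mu_\theta$ with $\theta(a)=1$.

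When $M$ is doubled, the roles of $a$ and $b$ in Lemma \ref{lem:lift} are exchanged. By (F3), the event that $N$ is even and $\n$ has a $\theta_b$-odd cycle has probability $2p^2$. Hence
\begin{equation}\label{eq:p}
\rho p'=p^2-\tfrac12D_1+D_2,
\end{equation}
where
\[
D_1=\PP[N\ge2\text{ and even}],\qquad D_2=\PP[\n\text{ has no $\theta_b$-odd cycle},\ \theta_{2b}(\zeta)=1].
\]

We write $\approx$ for equality up to a factor $1+O(\varepsilon\pi^{-C})$, with the worst $\varepsilon$ and $\pi$ among the tori involved. By \eqref{eq:id0}, doubling $M$ or $L$ multiplies $y$, up to an additive error $O(\varepsilon\pi^{-C})$, respectively by
\begin{equation}\label{eq:mult}
\Ru:=\frac{q_a^2}{\rho q_a'}=\frac{(\mu+p)^2}{\mu^2+p^2-D_1+2D_2+O(\err)},\qquad\Rr:=\frac{q_bq_a}{\rho q_{2a}'}\approx\frac{q_b}{q_{a+b}}.
\end{equation}

One can pass from $\Lambda$ to $2\Lambda$ through any of three intermediate lattices. By \eqref{eq:id1}, the two successive multipliers of $q_0$ have product $\approx q_aq_bq_{a+b}Z(\Lambda)^4/Z(2\Lambda)$, whichever one is used. So horizontal and vertical doublings commute, and they agree with two steps of the square flow. Put
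\[
Q(L,K)=\prod_{L\le M<KL}\tfrac12\Ru(L,M).
\]
For $j$ even and $L=L_j$, commuting $\log_2K$ times gives
\begin{equation}\label{eq:comm}
t_jt_{j+1}^2t_{j+2}\approx R_jR_{j+1}\frac{q_a(T_L)}{q_a(T_{2L})}\approx\Ru(L,KL)\,\Rr(L,2KL)\,\frac{Q(L,K)}{Q(2L,K)},
\end{equation}
with one error factor for each commutation.

\begin{prop}\label{prop:decay}
At $\beta_c$ we have $\chi_R/\chi_n\lesssim(R/n)^{2-c}$ for all $n\le R$.
\end{prop}
\begin{proof}
Fix $K$ and let $L\to\infty$. By Proposition \ref{prop:ring} and FKG, $\phi[\text{rank }2]\ge c(K)$ on $T(L,KL)$. By induction on $K$, using \eqref{eq:q} and \eqref{eq:id0}, we get $q_0\to0$ and $\pi\ge c(K)$. So $Q(L,K)$ stays between positive constants depending on $K$. Proposition \ref{prop:ring}, applied in $K$ disjoint horizontal bands, gives $\mu\le e^{-cK}$. Also $p=\mu+o(1)$.

To bound $D_1$, explore clusters until one is found on which $\zeta$ is $\theta_b$-odd. Another such cluster then exists with probability at most $2p$. Outside $\cE$, if $N\ge2$ then the first cluster has rank $1$, and if it has rank $1$ then so does $\n$. By \eqref{eq:rank1}, $\PP[\n\text{ has rank }1,\ N\text{ odd}]=2\mu p$. Hence
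\[
\PP[N\ge2]\le2p\,(2\mu p+\PP[N\ge2])+o(1),
\]
and $D_1\lesssim\mu p^2+o(1)$ for large $K$. As $D_2\ge0$, \eqref{eq:mult} shows that $\Ru(L,KL)\Rr(L,2KL)\le2.01$ for a large fixed $K$ and all large $L$.

Multiplying \eqref{eq:comm} over $l$ consecutive scales, the product of $t_j^2$ over $2l$ consecutive indices is $O(2.02^l)$. By \eqref{eq:id1} and \eqref{eq:st},
\[
\frac1{\rho(S_j)}=(1+o(1))\,t_{j+1}\,\frac{2+t_j}2\cdot\frac{q_a(S_{j+1})}{q_a(S_j)}.
\]
Since $2+t\le3\sqrt t$ on $[1,4]$ and $\frac94\cdot2.02^{3/4}<3.85$, the product of $1/\rho$ over these indices is $O(3.9^l)$. By \eqref{eq:chilift}, $\chi(T_{2^lL})\lesssim3.9^l\chi(T_L)$. Corollary \ref{cor:doubling} concludes.
\end{proof}

\section{Quantitative Estimates}\label{sec:quant}

\subsection{Upper Bounds on Crossings}

\begin{prop}\label{prop:arm}
For $\beta\le\beta_c$ we have $\phi^1_{B_R}[B_n\lr\partial B_R]\lesssim(n/R)^c$.
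\end{prop}
\begin{proof}
We may take $\beta=\beta_c$ and $R/n$ large. Call the probability $\psi$. Use the notation of Proposition \ref{prop:ring}, with $\Gamma$ the boundary of $B_{60n}$, and work under $\phi^1_{B_R}$. By FKG, $F_{\mathbf x}$ and the arm occur together with probability at least $\psi\,\phi^1_{B_R}[F_{\mathbf x}]$. The arm then crosses one of the four paths $\gamma_j$.

Let $W$ be the subgraph induced by the vertices within graph distance $C$ of these paths. Let $z$ be the first vertex of $W$ connected to $\partial B_R$ by edges outside $W$. Along a geodesic from $z$ to the paths, successively open the edges that join distinct clusters. This changes neither the $\gamma_j$ nor $z$, and it connects some $x_j$ to $\partial B_R$.

Let $V$ be the number of points of $U$ connected to $\partial B_R$, so that $V^2\le Y$. Summing over $\mathbf x$,
\[
\psi\,(n^2\chi_n)^4\lesssim\phi^1[V^2Y^3]\le\phi^1[V]^{1/2}\phi^1[Y^{15/2}]^{1/2}\lesssim\phi^1[V]^{1/2}(n^2\chi_n)^{15/4}.
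\]
Now $\phi^1[V]\lesssim n^2\av{\sigma_0}^+_{B_{R/2}}$. Lemma \ref{lem:hyper}, in the wired box $B_{R/4}$ at scale $R/100$, gives $(\av{\sigma_0}^+_{B_{R/2}})^2\lesssim\chi_R/R^2$. Hence $\psi^4\lesssim(n/R)^2\chi_R/\chi_n$, and Proposition \ref{prop:decay} applies.
\end{proof}

\begin{cor}\label{cor:rsw}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\beta\le\beta_c$. Whatever the other edges, an annulus $B_{2n}\setminus B_n$, or a horizontal band of height $L$ in $T(L,KL)$, is not crossed with probability at least $c$. On $T(L,KL)$ we have $\pi\ge e^{-CK}$ and $p\le e^{-cK}$.
\item[(b)] Let $|\beta-\beta_c|\le R^{-2}$. Whatever the edges outside $B_R(z)$, the following has probability $1-O((n/R)^c)$. At least $c\log(R/n)$ disjoint annuli of ratio at least $2$ in $B_R(z)\setminus B_n(z)$ each contain a whole FK cluster with a cycle that is odd around $z$.

Consequently $\varepsilon(T)\lesssim L^{-c}$ when the shortest period $L$ satisfies $|\beta-\beta_c|\le L^{-1/2}$.
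\item[(c)] At $\beta_c$, the laws of the spins in $B_n$ given any two spin configurations outside $B_{2n}$ have mutual densities at most $C$.
\end{enumerate}
\end{cor}
\begin{proof}
(a) Cover the middle curve of the annulus or band by small boxes, and use Proposition \ref{prop:arm} and FKG. This also bounds $p$. For $\pi$, cover the torus by $O(K)$ boxes with uncrossed annuli around them.

(b) Explore dyadic annuli from the outside, in groups of three. By (a) and Proposition \ref{prop:ring}, with conditional probability at least $c$ the middle one has an odd cycle and the other two are not crossed. Changing $\beta$ by $R^{-2}$ changes probabilities in $B_R(z)$ by a bounded factor. This proves the first claim.

By (F1), $\eta$ is odd on each of these clusters independently with probability $1/2$. It then has a cycle there which crosses both given paths, and sprinkling joins the three with probability at least $c$. Take $R=L^{1/4}$ and $n$ constant.

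(c) The partition function $Z(\sigma,\sigma')$ of the annulus, given the inner and outer spins, is log-supermodular. So all its cross-ratios are at most the square of the extreme one, which is $(Z(+,+)/Z(+,-))^2$. The ratio $Z(+,-)/Z(+,+)$ is the wired probability that the annulus is not crossed, and (a) applies.
\end{proof}

\subsection{The Expanding Eigenvalue}

\begin{lem}\label{lem:pure}
Let $\lambda\ge1$, $\beta\le\beta_c$ and $L\le\lambda/m$. On $T(L,KL)$, for $L,K\ge C(\lambda)$,
\[
\mu\le e^{-c(\lambda)K},\qquad D_1+D_2\le e^{-c(\lambda)K}p^2.
\]
\end{lem}
\begin{proof}
Constants here depend on $\lambda$. Proposition \ref{prop:ring} with $n=L/(1000\lambda)$ gives a $\theta_a$-odd cycle in each band with conditional probability at least $c$. This bounds $\mu$. Arguing as in Corollary \ref{cor:rsw}(b), $\eta_2$ has $\theta_a$-odd cycles in at least $cK$ disjoint bands, except with probability $e^{-cK}$. Each of them crosses every cycle with nonzero $b$-coordinate.

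So $\n_2$ fails to join two given components of $\eta_1$ containing $\theta_b$-odd cycles with probability at most $e^{-cK}$. There are at least $l$ such components with probability at most $(2p)^l$. Given $(\n,\zeta)$ with $N\ge2$, two of them lie in distinct clusters with probability at least $1/4$. This bounds $D_1$.

Let $F$ be the event that $\eta_1$ has no $\theta_b$-odd cycle and $\theta_{2b}(\eta_1)=1$. On $F$, some cycle of $\eta_1$ has nonzero $b$-coordinate. Its lift to $T(L,2KL)$ crosses both lifts of each of the above cycles of $\eta_2$. So, given $F$, the graph $\n$ has a $\theta_b$-odd cycle except with probability $e^{-cK}$. Hence $D_2\le2e^{-cK}\PP[F]$. By (F3),
\[
\PP[F](1-p-e^{-cK})\le\PP[\theta_b(\eta_1)=\theta_b(\eta_2)=0,\ \n\text{ has a $\theta_b$-odd cycle}]=p^2.\qedhere
\]
\end{proof}

Let $K_L$ be the largest power of $2$ below $c_0\log L$, where $c_0$ is small. Define $Q(L)=Q(L,K_L)$ at $\beta_c$.

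\begin{cor}\label{cor:mult}
At $\beta_c$ we have $q_0=O(L_j^{-c})$ on $S_j$, and $y=O(L^{-c})$ on $T(L,KL)$ for $K\le4K_L$. Moreover $Q(L)\asymp1$, and for $j$ even and $L=L_j$,
\begin{equation}\label{eq:two}
R_jR_{j+1}=2\,\frac{Q(L)\,q_a(T_{2L})}{Q(2L)\,q_a(T_L)}+O(L^{-c}).
\end{equation}
In particular $R_jR_{j+1}\cdots R_{l-1}\asymp L_l/L_j$. Decreasing $c_0$ changes $Q(L)$ by $o(1)$.
\end{cor}
\begin{proof}
By \eqref{eq:expand} and Corollary \ref{cor:rsw}(b), $|s_{j+1}|\ge1.2|s_j|-CL_j^{-c}$ for large $j$. As $s_j\to0$, this forces $s_j=O(L_j^{-c})$. For $K\le4K_L$ we have $\pi\ge L^{-Cc_0}$, so all errors $\varepsilon\pi^{-C}$ are $O(L^{-c})$. The bound on $y$ then follows from \eqref{eq:id0}, since $\rho\ge1-2p\ge c$ for vertical doublings.

By \eqref{eq:mult} and Lemma \ref{lem:pure}, both $\frac12\Ru(L,KL)$ and $\Rr(L,KL)$ equal $1+O(e^{-cK}+L^{-c})$. For bounded $K$ they lie between positive constants. The remaining claims follow from \eqref{eq:comm} with $K=K_L$.
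\end{proof}

\section{The Thermal Direction}\label{sec:th}

The flow doubles $q_0$ when lengths double. To conclude that $|\partial_\beta q_0|\asymp L$ we need two more facts. The errors must remain small after differentiation, and the temperature must have a nonzero component in the expanding direction. For the second we shall compare it with a perturbation of large range.

We therefore consider the couplings $\beta_cJ+uk$, for two choices of $k$. Either $k=J$, and we set $r=r_0$, or $r$ is large and
\[
k=k_r:=\frac{\mathbf 1_{0<|w|\le r}}{r^2\chi_r}.
\]
In the second case the couplings $uk$ sit on additional edges, called \emph{long}. A dot denotes $\partial_u$ at $u=0$. We put $\ell_j=L_j/r$ and consider only $j$ with $\ell_j\ge C$. \textbf{Constants in this section do not depend on $r$ unless indicated.}

\subsection{Fluctuations of the Energy}
Let $\cH_U=\frac12\sum_{x\in U}\sum_wk(w)\sigma_x\sigma_{x+w}$, and let $\|X\|_{\psi_1}=\inf\{t:\EE e^{|X|/t}\le2\}$. In the critical free state on $\Z^2$, let $\cN(n)$ be the supremum of $\|\cH_U-\av{\cH_U}\|_{\psi_1}$ over rectangles $U$ with sides at most $n$.

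\begin{prop}\label{prop:noise}
For every small $\gamma>0$ and all $n\ge r$, we have $\cN(n)\le C(\gamma)(n/r)^{1+\gamma}$. The function $q_0(S_j)$ is analytic and bounded on $|u|\le c(\gamma)\ell_j^{-1-\gamma}$. Moreover
\begin{equation}\label{eq:dot}
\dot q_0(S_{j+1})=R_j\,\dot q_0(S_j)+O(\ell_j^{1-c}).
\end{equation}
\end{prop}
\begin{proof}
By Griffiths' inequalities, (F4) and Corollary \ref{cor:doubling}, $\cN(r)\lesssim1$. So $\cN(n)\lesssim(n/r)^2$. We assume that $\cN(n')\le C_*(n'/r)^{1+\gamma}$ for all $r\le n'\le n$, with $C_*\ge1$, and extend this bound to a larger scale. Below, $L_j\le100n$, and constants do not depend on $C_*$.

\emph{Step 1: analyticity.} The quantity $Z\mu_\theta$ is, up to the same normalisation as $Z$, the partition function of the spin model with signs twisted by $\theta$. In any embedded box the twist is removed by a change of gauge. So, by Corollary \ref{cor:rsw}(c), the total energy $\cH$ minus its full-plane mean has $\psi_1$-norm $O(C_*\ell_j^{1+\gamma})$ on $S_j$ and $S_{j+1}$, for every twist. Put $u_j=c/(C_*\ell_j^{1+\gamma})$. On the disc $|u|\le u_j$, the functions $\mu_\theta$ and $\rho$ are analytic and within ten per cent of their values at $0$. For $u\in[0,u_j]$ we thus have $\pi\ge c$. Also, the density of the perturbed spin measure with respect to the critical one is bounded in $L^2$.

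\emph{Step 2: the errors in Proposition \ref{prop:cover} are $O(\ell_j^{-c})$ for $u\in[0,u_j]$.} For $k=J$ this is Corollary \ref{cor:rsw}(b). For $k=k_r$ put $R=r\ell_j^{1/20}$. Given long edges $e_1,\dots,e_l$ all belong to $\eta$ with probability at most $\av{\prod_iuk_{e_i}\sigma_{e_i}}_u$, where $\sigma_e$ is the product of the two spins. Use Cauchy-Schwarz, (F4) and Proposition \ref{prop:decay}. For $l\le3$, a given box of radius $4R$ meets $l$ long edges of $\eta$ with probability $\lesssim(u(R/r)^4)^l\le\ell_j^{-4l/5}$. So, except with probability $O(\ell_j^{-2/5})$, no box of radius $2R$ meets three long edges of $\eta_1$.

Fix $z$. The FK configuration on the original edges also has a density bounded in $L^2$. So, except with probability $O(\ell_j^{-c})$, the event of Corollary \ref{cor:rsw}(b) holds for the second current between the radii $2r$ and $R$, and no long edge of $\eta_2$ meets $B_R(z)$. Two paths of $\eta_1$ crossing at $z$ use long edges in boundedly many of the annuli. As before, they are joined except with probability $O(\ell_j^{-c})$. The proof of Proposition \ref{prop:cover} now applies.

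\emph{Step 3: $q_0$ is nearly constant.} We use a consequence of Taylor's formula. If $F$ is analytic and bounded on $|u|\le u_j$, and $|F|\le\delta$ on $[0,u_j/4]$, then on this interval
\begin{equation}\label{eq:interp}
|F'|\lesssim\delta^{1/2}u_j^{-1},\qquad|F''|\lesssim\delta^{1/3}u_j^{-2}.
\end{equation}
Apply this to $F=q_0(S_{j+1})-R_jq_0(S_j)$. Let $\Delta_j(u)=|q_0(S_j,u)-q_0(S_j,0)|$. Since $q_0(S_j,0)=O(L_j^{-c})$, we obtain for $0\le u\le u_j/4$
\[
\Delta_{j+1}\le R_j(0)(1+Cu/u_j)\Delta_j+C\ell_j^{-c}u/u_j.
\]
At the first scale $\Delta\lesssim C_*u$. Take $\gamma<c/2$ and iterate, using Corollary \ref{cor:mult}. This gives $\Delta_j+\Delta_{j+1}\lesssim C_*u\ell_j\lesssim\ell_j^{-\gamma}$ on $[0,u_j/4]$.

\emph{Step 4: the variance.} By \eqref{eq:mono} and \eqref{eq:id1}, $\log\rho(S_j)$ varies by $O(\ell_j^{-\gamma})$ on $[0,u_j/4]$. Let $V_j$ be the critical variance of $\cH$ on $S_j$. Differentiating $Z'=\rho Z^2$ twice and using \eqref{eq:interp},
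\[
V_{j+1}=2V_j+\partial_u^2\log\rho(S_j)|_{u=0}\le2V_j+CC_*^2\ell_j^{2+5\gamma/3}.
\]
Hence $V_j\lesssim C_*^2\ell_j^{2+5\gamma/3}$. The exponent is smaller than the one we assumed.

\emph{Step 5: closing the induction.} Cut a rectangle with sides at most $Kn$ into at most $K^2$ rectangles $U$, along a grid of mesh $n$. Sort them into boundedly many classes, within which the concentric boxes of radius $5n$ are disjoint. Condition on the spins outside the concentric boxes of radius $4n$ of one class. The $\cH_U$ become independent. By Corollary \ref{cor:rsw}(c) and Bernstein's inequality, their conditionally centred sum has $\psi_1$-norm $O(K\cN(n))$.

Choose $j$ with $50n\le L_j\le100n$. By Griffiths' inequality, $\cH_U$ has variance at most $V_j$ on $S_j$. By Corollary \ref{cor:rsw}(c), all conditional means of $\cH_U$ therefore lie within $C\sqrt{V_j}$ of each other. Thus
\[
\cN(Kn)\le CK\cN(n)+CK^2\sqrt{V_j}\le CC_*(Kn/r)^{1+\gamma}\big(K^{-\gamma}+K(n/r)^{-\gamma/6}\big).
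\]
Fix $K$ with $CK^{-\gamma}\le1/2$. The induction closes once $n/r$ exceeds a constant depending on $\gamma$, and we choose $C_*$ to cover the smaller scales.

Finally, \eqref{eq:dot} is the first bound of \eqref{eq:interp} for the function $F$ of Step 3, with $\gamma$ fixed and small. The term $\dot R_j\,q_0(S_j)$ is $O(L_j^{-c}/u_j)$.
\end{proof}

\begin{cor}\label{cor:slope}
The following limit exists at $\beta_c$, and does not depend on $c_0$:
\[
A:=\lim_{L\to\infty}-\frac{2Q(L)}{L}\cdot\frac{\partial_\beta q_0(T_L)}{q_a(T_L)}\in[0,\infty).
\]
\end{cor}
\begin{proof}
By \eqref{eq:dot} with $k=J$ and by \eqref{eq:two}, doubling $L$ multiplies this expression by $1+O(L^{-c})$ and adds $O(L^{-c})$.
\end{proof}

\subsection{Positivity of the Slope}
Work on $S_j$ at $\beta_c$, and write $G(w)=G_{S_j}(0,w)$. For $x,y\in\Z^2$, consider the currents with sources at the projections of $x$ and $y$. A path between the sources is closed up by the projection of the segment $[x,y]$. Let $F_\theta$ be the event that $\n$ has no $\theta$-odd cycle and that such a closed path is $\theta$-odd. Put
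\[
\nu_\theta(y-x)=\PP^{xy}[F_\theta],\qquad I_\theta(w)=G(w)\nu_\theta(w),\qquad I=\sum_\theta I_\theta .
\]
Let $G^\theta(w)$ be $Z^{-1}$ times the weight of the graphs $\eta$ with sources $0,w$, each signed by $(-1)^\theta$ of the closed-up graph. By (F3), $\PP^{xy}[\n\text{ has no $\theta$-odd cycle}]=\mu_\theta$, and $G^\theta=\mu_\theta G-2I_\theta$. The derivative of $\mu_\theta$ in the coupling of an edge with displacement $w$ is $G^\theta(w)-\mu_\theta G(w)$. So, by \eqref{eq:q},
\begin{equation}\label{eq:russo}
-\dot q_0=\tfrac12L_j^2\sum_wk(w)I(w).
\end{equation}
Also $\nu_\theta(0)=0$, and $\nu_\theta(w)+\nu_\theta(w+a)=\mu_\theta$ for a period $a$ with $\theta(a)=1$.

We need a form of Ginibre's inequality, used in a similar way in \cite{LPf}:
\begin{equation}\label{eq:gin}
G(y)G(y')\,|\nu_\theta(y)-\nu_\theta(y')|\le G(y'-y)\,\PP^{yy'}[F_\theta,\ 0\lr y]\le I_\theta(y'-y).
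\end{equation}
Indeed, the left side is half the modulus of $G^\theta(y)G(y')-G^\theta(y')G(y)$. By (F3), both products are sums over the same pairs $(\n,\zeta)$: those where $\zeta$ has sources $y,y'$, where $0\lr y$, and where $\n$ has no odd cycle. The two signs are the parities of the paths from $0$ to $y$ and from $0$ to $y'$. They differ exactly on $F_\theta$.

\begin{lem}\label{lem:start}
For $k=k_r$ and $\ell_j\le\ell$ we have $|\dot q_0(S_j)|\ge c(\ell)$.
\end{lem}
\begin{proof}
Constants here depend on $\ell$. Fix $\theta$ and $a$ as above, and let $\iota=\chi_r^{-1}\sum_{|w|\le r}I_\theta(w)\lesssim1$. By \eqref{eq:russo} it suffices to show $\iota\gtrsim1$.

By Corollary \ref{cor:doubling} and \eqref{eq:chilift}, $\chi(S_j)\lesssim\chi_r$. By Lemma \ref{lem:tube} with $n=r/100$, the sum of $G$ over any box $B$ of radius $r/8$ is $\gtrsim\chi_r$. Let $\nu(B)$ be the $G$-weighted mean of $\nu_\theta$ on $B$. Sum \eqref{eq:gin} over two such boxes $B,B'$ with centres within $r/2$. Translation invariance, Cauchy-Schwarz and (F5) give
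\[
\chi_r^2\,|\nu(B)-\nu(B')|\lesssim\sum_{|w|\le r}G(w)\,\EE^{0w}[\mathbf 1_{F_\theta}|\mathcal C|]\le(\iota\chi_r)^{1/2}(2\chi(S_j)^3)^{1/2}.
\]
So $|\nu(B)-\nu(B')|\lesssim\sqrt\iota$. For $B=B_{r/8}$ we have $\nu(B)\lesssim\iota$ and $\nu(B+a)=\mu_\theta-\nu(B)$. A chain of boundedly many boxes joins $B$ to $B+a$, and $\mu_\theta\ge c$.
\end{proof}

The constant $c(\ell)$ may be too small to beat the error in \eqref{eq:dot}. The next lemma replaces that error by a relative one.

\begin{lem}\label{lem:rel}
For $k=k_r$, as $r\to\infty$ with $\ell_j$ fixed,
\[
|\dot q_0(S_{j+1})|\ge(1-C\ell_j^{-c})R_j\,|\dot q_0(S_j)|-o(1).
\]
\end{lem}
\begin{proof}
Differentiate \eqref{eq:id0}. All derivatives are bounded and $q_0,q_0'\to0$, so
\[
\rho\,|\dot q_0'|=q_d|\dot q_0|-\dot\PP[E_1]+2\dot\PP[E_2]+o(1).
\]
To first order in $u$ at most one long edge $e=\{x,y\}$ is present, and it belongs to $\zeta$. Hence
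\[
\dot\PP[E]=2\sum_ek_eG(y-x)\big(\PP^{xy}[E\text{ holds after adding }e]-\PP[E]\big).
\]
The sum $\sum_ek_eG(y-x)$ is bounded and $\PP[E_2]\to0$, so $\dot\PP[E_2]\ge-o(1)$. It remains to show that the event ``$\cE$ holds after adding $e$'' has total weight $O(\ell_j^{-c}|\dot q_0|)+o(1)$.

\emph{Case 1: $\cE$ holds without $e$.} Put the sources in the second current, and argue as in Proposition \ref{prop:cover}. After summing over $e$, the FK configuration behind the second current has density $\EE[\cH\mid\omega]$, which is bounded in $L^2$. So the event of Corollary \ref{cor:rsw}(b) fails with weight $o(1)$. At most one of its clusters contains the sources, and the others join paths as before. This case has weight $o(1)$.

\emph{Case 2: $\cE$ fails without $e$.} Then a cluster $\mathcal C'\ne\mathcal C$ has a cycle of class $h\ne0$, and the following holds for the parity $\theta$ vanishing on $h$:
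\begin{equation}\label{eq:C}
\mathcal C\text{ has no $\theta$-odd cycle, and its paths from $x$ to $y$, closed by $e$, are $\theta$-odd.}
\end{equation}
Put the sources in the first current, and let $\gamma\subset\eta_1$ join them. Given $(\n,\zeta)$, with probability at least $1/4$ the class of $\eta_1\cap\mathcal C'$ is $h$. Then a winding component of $\eta_1$ in $\mathcal C'$ crosses $\gamma$ or $e$.

If it crosses $\gamma$, then $\n_2$ has failed to join the two. As in Proposition \ref{prop:cover}, this has probability $O(\err)=o(1)$. If it crosses $e$, then $\eta_1\setminus\mathcal C$ has a path from $B_{2r}(x)$ to distance $L_j/4$. Given $\mathcal C$, this has probability $O(\ell_j^{-c})$, by (F1), (F3) and Proposition \ref{prop:arm}. On the other hand, given $\mathcal C$ satisfying \eqref{eq:C}, the event $F_\theta$ has probability at least $\mu_\theta\ge c$. So this last possibility has probability $O(\ell_j^{-c}\nu_\theta(y-x))$. Summing with \eqref{eq:russo} concludes.
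\end{proof}

\begin{prop}\label{prop:nondeg}
We have $A>0$.
\end{prop}
\begin{proof}
Fix a power of two $\ell$ so large that the terms $C\ell_j^{-c}$ of Lemma \ref{lem:rel} with $\ell_j\ge\ell$ sum to at most $1/2$. Let $r$ and $\ell'>\ell$ be powers of two. By Lemmas \ref{lem:start} and \ref{lem:rel} and Corollary \ref{cor:mult}, for $r\ge r(\ell')$ we have $|\dot q_0(S_j)|\ge c\,\ell'$ at the scale where $\ell_j=\ell'$. Here $c$ does not depend on $\ell'$. From that scale on, \eqref{eq:dot} gives
\[
|\dot q_0(S_j)|\ge(c-C\ell'^{-c})\,\ell_j.
\]
Choose $\ell'$ large, and then $r$. By \eqref{eq:russo}, for this fixed $r$ and all large $j$, $\sum_{|w|\le r}I(w)\ge c(r)/L_j$.

Now sum \eqref{eq:gin} along a lattice path from $0$ to $w$. On such a path $G\ge c(r)$, so $I(w)\le C(r)\sum_vJ_vI(v)$ for $|w|\le r$. By \eqref{eq:russo} with $k=J$, we get $-\partial_\beta q_0(S_j)\gtrsim L_j$.
\end{proof}

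\section{Asymptotic Analysis of the Mass}\label{sec:mass}

\subsection{From Long Tori to the Plane}

\begin{lem}\label{lem:plane}
Let $\beta<\beta_c$, $L\le\lambda/m$ and $L,K\ge C(\lambda)$. On $T(L,KL)$,
\[
\Big|\frac1{KL}\log\frac\mu p-m\Big|\le\frac CL,
\]
where $C$ does not depend on $\lambda$.
\end{lem}
\begin{proof}
By \eqref{eq:p}, Lemma \ref{lem:pure} and $1-2p\le\rho\le1$, the ratio $p(L,2M)/p(L,M)^2$ lies in $[1/2,2]$ for all $M\ge KL$. So $-M^{-1}\log p(L,M)$ has a limit $m_L$, and is within $1/M$ of it. Since $\mu\ge\pi\ge e^{-CK}$, it remains to prove $|m_L-m|\lesssim1/L$.

For any fixed $L$, changing the edges along a horizontal circle costs a bounded factor. So, with constants depending on $L$, the probability that a cylinder of height $M$ is crossed is approximately multiplicative in $M$. It is comparable both to $p(L,M)$ and to $G_{T(L,M)}(0,x)^2$, where $x$ is at height $M/2$. Thus $m_L$ is defined for every $L$, and $G_{T(L,M)}(0,x)=e^{-m_LM/2+o(M)}$. Now apply \eqref{eq:Glift}, with $\rho\ge\mu_{\theta_a}\ge e^{-CM/L}$. This gives $|m_{2L}-m_L|\lesssim1/L$ for all large $L$.

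Finally, $m_L\to m$. Griffiths' inequalities give $m_L\le-n^{-1}\log g_{L/4}(in)$ for each $n\le L/4$, so $\limsup m_L\le m$. The Simon-Lieb inequality \cite{Sim,Lieb} in boxes of radius $n<L/4$, with $g_n(w)\le e^{-m|w|}$, gives $m_L\ge m-C\log n/n$.
\end{proof}

\begin{prop}\label{prop:mass}
We have $m(\beta)/(\beta_c-\beta)\to A$ as $\beta\uparrow\beta_c$.
\end{prop}
\begin{proof}
Fix a large $\lambda$, and let $\delta=\beta_c-\beta$. For large $L\le\lambda/m$, define on $T(L,K_LL)$
\[
\tau_L=\frac1{K_LL}\log\frac\mu p=\frac{2\operatorname{artanh}y}{K_LL}.
\]
By Lemma \ref{lem:plane}, $|\tau_L-m|\le C/L$. That lemma also gives $p,\mu\ge e^{-C(\lambda)K}$ at large aspect ratio $K$. Choose $c_0$ small in terms of $\lambda$. Then, for $\delta\le L^{-1/2}$ and $K\le4K_L$, the covering errors are polynomially small even when divided by $p^2$ or $\mu^2$. Also $p\lesssim\mu$, since $q_0$ decreases with $\beta$ and Corollary \ref{cor:mult} holds at $\beta_c$.

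\emph{The quantity $\tau_L$ is nearly conserved.} When $M$ is doubled, \eqref{eq:id0}, \eqref{eq:p} and Lemma \ref{lem:pure} show that $\mu/p$ is squared, up to a factor $1+O(L^{-c(\lambda)})$. When $L$ is doubled, put $\psi=w_b-w_{a+b}$, so that $|\psi|\le p$. Then \eqref{eq:sig} and \eqref{eq:dis} read
\[
\rho p'=(1-p)p+\mu\psi+O(\err),\qquad\rho\mu'=(1-p)\mu+p\psi+O(\err).
\]
So $\mu/p$ is unchanged, up to a factor of the same kind. Hence there is $c_1=c_1(\lambda)>0$ such that, for large $L$,
\begin{equation}\label{eq:cons}
|\tau_{2L}-\tau_L|\le L^{-1-c_1}\qquad\text{if }2L\le\min(\lambda/m,\delta^{-2}).
\end{equation}

\emph{Its value at small scales.} Let $\delta\le L^{-1-c_1/2}$ and $L\le\lambda/m$. Use Proposition \ref{prop:noise} with $\gamma<c_1/4$, Taylor's formula, and Corollaries \ref{cor:mult} and \ref{cor:slope}. As $L\to\infty$,
\[
y(T_L,\beta)=(A+o(1))\frac{L\delta}{2Q(L)}+O(L^{-c}).
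\]
Double $M$ until it reaches $K_LL$. At bounded aspect ratio, $\Ru$ differs from its critical value by $o(1)$, by \eqref{eq:mono} and Proposition \ref{prop:cover}. At large aspect ratio $K$, \eqref{eq:mult} and Lemma \ref{lem:pure} give $\Ru=2+O(e^{-c(\lambda)K}+y^2+L^{-c(\lambda)})$. So $y$ stays polynomially small, and the product of the multipliers is $(1+o(1))K_LQ(L)$. Decreasing $c_1$ if necessary,
\begin{equation}\label{eq:lin}
\tau_L=(A+o(1))\delta+O(L^{-1-c_1}).
\end{equation}

\emph{Conclusion.} Let $L^-$ and $L^+$ be the largest powers of $2$ with $\delta\le(L^-)^{-1-c_1/2}$ and $L^+\le\lambda/m$. Both tend to infinity as $\delta\to0$. We have $L^+>L^-$: otherwise \eqref{eq:lin} would give $\tau_{L^+}=o(1/L^+)$, whereas $\tau_{L^+}\ge(\lambda/2-C)/L^+$.

By \eqref{eq:lin} and \eqref{eq:cons}, $\tau_L=(A+o(1))\delta$ for $L^-\le L\le\min(L^+,\delta^{-2})$. Since $\tau_L\le(\lambda+C)/L$ and $A>0$, every such $L$ is $O(\lambda/\delta)$. So the range includes $L^+$, and
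\[
|m-(A+o(1))\delta|\le C/L^+\le2Cm/\lambda.
\]
Let $\delta\to0$, and then $\lambda\to\infty$.
\end{proof}

\subsection{The Characteristic Length}\label{sub:char}
We finish the proof of Theorem \ref{thm:window}. Let $\delta=|\beta-\beta_c|$, with $\beta$ on either side of $\beta_c$, and fix a small $c_2>0$. By Proposition \ref{prop:noise}, $|q_0(S_j)|<\epsilon$ while $L_*\le L_j\le\delta^{-1/(1+c_2)}$. At the end of this range, $|q_0|\asymp\delta L_j$, by Taylor's formula and Proposition \ref{prop:nondeg}.

Beyond it, suppose that $|q_0(S_j)|$ is below a small constant and that $L_j\le\delta^{-2}$. Then $\pi\ge c$, by \eqref{eq:mono} and \eqref{eq:q}. Proposition \ref{prop:cover} and \eqref{eq:mono} give
\[
q_0(S_{j+1})=R_j(\beta_c)\big(1+O(|q_0(S_j)|)\big)\,q_0(S_j)+O(L_j^{-c}).
\]
By Corollary \ref{cor:mult}, $|q_0|$ grows geometrically, so the relative errors have a bounded sum. The additive errors are negligible if $c_2<c$. Hence $|q_0(S_j)|\asymp\delta L_j$ until it reaches that small constant. Since $w_0-\frac12=q_0/2$, this gives $L(\beta)\asymp\epsilon/\delta$. \qed

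\appendix
\section{Moments of the Sourced Cluster}
We recall the proof of (F5) from \cite{AD}, since we use it on general graphs. The switching lemma gives
\[
G(x,y)\PP^{xy}[u\in\mathcal C]=G(x,u)G(u,y),\qquad G(x,y)\PP^{xy}[u,v\in\mathcal C]=G(x,u)G(u,y)\,P,
\]
where $P$ is the probability that $u\lr v$ for two currents with sources $x,u$ and $u,y$.

Let $\mathcal D$ be the cluster of $v$ for two sourceless currents. Put $X=G_{H\setminus\mathcal D}(x,u)/G(x,u)$ and $Y=G_{H\setminus\mathcal D}(u,y)/G(u,y)$, with a ratio set to zero if one of its points lies in $\mathcal D$. Both take values in $[0,1]$. Conditioning on the cluster of $v$ gives $1-P=\EE[XY]\ge\EE X+\EE Y-1$. It also gives $1-\EE X=\PP^{xu}[v\in\mathcal C]$ and $1-\EE Y=\PP^{uy}[v\in\mathcal C]$. Hence
\[
G(x,y)\PP^{xy}[u,v\in\mathcal C]\le G(x,v)G(v,u)G(u,y)+G(x,u)G(u,v)G(v,y).
\]
Summing over $u$ and $v$ proves (F5).

\end{document}
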